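\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{hypo}[theo]{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}

\title{Exact decay rates and strange eigenmodes\\ for diffusions with random switching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Fokker--Planck equation on a compact manifold when its drift switches between finitely many smooth vector fields at the jump times of a Markov chain. Solutions are known to merge at least exponentially fast, but the general lower bound on their distance is doubly exponential. Under a geometric condition, which holds for a generic pair of fields and for alternating sine shears, we prove that the convergence is exactly exponential, for every diffusivity, all switching rates and all initial data. The normalised difference of two solutions has an invariant measure, under which its frequency has moments of all orders. With an irreducibility and a proximality assumption, this measure is unique and all differences align exponentially fast with one random profile. This establishes the strange eigenmode for a version of Pierrehumbert's model. We also show that, for an arbitrary bounded velocity field and a given initial datum, superexponential decay can occur only for a set of diffusivities of Hausdorff dimension zero.
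\end{abstract}

\section{Introduction}

Switching at random between a few steady flows is a standard model for the stirring of a tracer. Cloez and Hairer \cite{CH} gave general criteria for the exponential ergodicity of switching processes, and they observed (\cite{CH}, Remark~4.2) that these apply to the infinite-dimensional process obtained by switching between Fokker--Planck equations. For randomly alternating shears, exponential mixing was proved in \cite{BCG,Coo}. All these results are upper bounds. They do not say whether the convergence has an exponential rate in the strict sense, nor what a solution looks like as it converges.

A simple example is the equation
\begin{equation}\label{eq:shear}
\partial_t\rho+X_{I_t}\cdot\nabla\rho=\kappa\Delta\rho,\qquad X_1=(\sin y,0),\quad X_2=(0,\sin x),
\end{equation}
on the two-dimensional torus, where $I$ is a two-state Markov chain and $\rho$ has mean zero. In simulations of models of this kind, Pierrehumbert \cite{Pie} found that $\rho_t/\|\rho_t\|$ settles into a statistically steady pattern, the \emph{strange eigenmode}, while $\|\rho_t\|$ decays at a constant exponential rate. Miles and Doering \cite{MD} gave further evidence that diffusion limits the scales that stirring can reach. The general lower bound is however only $\exp(-C\e^{Ct})$ \cite{Poo}, and Rowan \cite{Row} constructed bounded velocity fields with superexponentially decaying solutions.

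In probabilistic terms, the normalised solution is a switching process on an infinite-dimensional sphere, and it might escape to high frequencies. We will show that it does not. Our setting consists of:
\begin{itemize}
\item a compact connected Riemannian manifold $M$ without boundary, and a diffusivity $\kappa>0$;
\item a finite set $F\ni1$ and smooth vector fields $(X_i)_{i\in F}$, which need not be divergence free;
\item an irreducible continuous-time Markov chain $(I_t)_{t\ge0}$ on $F$.
\end{itemize}
We set $L_i\rho=\kappa\Delta\rho-\dv(X_i\rho)$ and write $S_t$ for the solution operator of
\begin{equation}\label{eq:FP}
\partial_t\rho=L_{I_t}\rho .
\end{equation}
It acts on the space $H$ of real functions in $L^2(M)$ with mean zero, whose norm is denoted by $\|\cdot\|$. The squared frequency of $u\ne0$ is
\[
\Lambda(u)=\|\nabla u\|^2/\|u\|^2 .
\]
Since $S_t$ is injective, $([S_tu],I_t)$ is a Feller process on $\mathrm P(H)\times F$, where $[u]\in\mathrm P(H)$ is the line spanned by $u$. We call it the \emph{projective process}.

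\subsection{Two criteria with a non-degeneracy assumption}

Let $\mathcal G$ be the group of transformations of $T^*M$ generated by the geodesic flow and by the cotangent lifts of the flows of the differences $X_i-X_j$.

\begin{hypo}[Covectors can be shortened]\label{hyp:short}
For every $\xi\in T^*M$ with $|\xi|=1$, there is $g\in\mathcal G$ such that $|g\xi|<1$.
\end{hypo}

This condition involves neither $\kappa$ nor the switching rates. We check in Section~\ref{sec:ex} that it holds for \eqref{eq:shear} and for an open dense set of pairs of vector fields. Our main result is the following.

\begin{theo}[Exact exponential rate]\label{th:main}
Suppose that Assumption~\ref{hyp:short} holds.
\begin{enumerate}
\item[(i)] There is a function $\lambda:H\setminus\{0\}\to\R$, taking finitely many values, such that for every $u\neq0$ and every initial state of $I$,
\[
\lim_{t\to\infty}\frac1t\log\|S_tu\|=\lambda(u)\qquad\text{almost surely.}
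\]
If $u$ is the difference of two probability densities, then the Wasserstein distance $\mathcal W_1$ and the total variation distance between the corresponding solutions of \eqref{eq:FP} have the same exponential rate $\lambda(u)$.
\item[(ii)] For every $p\ge1$ there is a constant $C_p$ such that, whenever $\Lambda(u)<\infty$,
\begin{equation}\label{eq:moments}
\limsup_{t\to\infty}\frac1t\int_0^t\E\,\Lambda(S_su)^p\,\dd s\le C_p .
\end{equation}
The projective process has an invariant probability measure, and every such measure $\pi$ satisfies $\int\Lambda^p\,\dd\pi\le C_p$.
\end{enumerate}
\end{theo}

Uniqueness needs a further assumption: for instance, \eqref{eq:shear} preserves the even and the odd functions. Let $\mathcal T$ be the set of finite products of the operators $\e^{tL_i}$ on $H$, with $t>0$ and $i\in F$. A closed subspace is \emph{invariant} if $\mathcal T$ maps it into itself.

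\begin{hypo}[Irreducibility and proximality]\label{hyp:irr}
The only closed invariant subspaces are $\{0\}$ and $H$, and the norm closure of $\R_+\mathcal T$ contains an operator of rank one.
\end{hypo}

\begin{theo}[Strange eigenmode]\label{th:mode}
Under Assumptions~\ref{hyp:short} and~\ref{hyp:irr}, the function $\lambda$ is constant. The projective process has a unique invariant probability measure, to which it converges in law from every initial condition. Moreover, there is $\gamma>0$ such that, for all $u,v\in H\setminus\{0\}$, almost surely there is $c\ne0$ with
\[
\|S_tu-c\,S_tv\|\le\e^{-\gamma t}\|S_tu\|\qquad\text{for all large }t .
\]
\end{theo}

Both assumptions are verified in Section~\ref{sec:ex}, for every $\kappa$, for Pierrehumbert's shears with four possible phases.

The closest earlier results use a much richer noise. Hairer and Rosati \cite{HR} studied the projective process of linear SPDEs with multiplicative white noise. Hairer, Punshon-Smith, Rosati and Yoo \cite{HPRY} proved a lower bound on the exponent when the velocity solves the two-dimensional Navier--Stokes equations with non-degenerate stochastic forcing; uniqueness for such projective processes is treated in \cite{PR,LLL}. Lower bounds for white-in-time velocities are obtained in \cite{CC,Sta}. On the deterministic side, Liu and Haller \cite{LH} constructed strange eigenmodes under a gap condition on the spectrum of the Laplacian. Here the velocity is bounded and may take only two values, the noise consists of finitely many random times per unit interval, and the manifold is arbitrary. We are not aware of an earlier exponential lower bound that covers \eqref{eq:shear} for small $\kappa$.

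Our constants depend on $\kappa$, so we do not obtain the conjectured Batchelor scaling $\Lambda\approx\kappa^{-1}$. Also, the exponential rate in Theorem~\ref{th:mode} is pathwise; we give no rate for the convergence in law.

\subsection{A criterion without non-degeneracy assumption}

If a very small set of diffusivities may be excluded, then superexponential decay can be ruled out with no randomness at all. The next result applies in particular to every switching signal.

\begin{theo}[Almost every diffusivity]\label{th:polar}
Let $b$ be a bounded measurable time-dependent vector field on $M$, and let $u\in H\setminus\{0\}$. Let $\rho^\kappa$ solve $\partial_t\rho=\kappa\Delta\rho-\dv(b\rho)$ with $\rho_0=u$. Then
\[
\limsup_{t\to\infty}\frac1t\log\|\rho^\kappa_t\|>-\infty
\]
for all $\kappa>0$ outside a set of zero logarithmic capacity, hence of Hausdorff dimension zero.
\end{theo}

Thus the superexponential decay in \cite{Row} disappears under almost every change of $\kappa$. Theorem~\ref{th:polar} is a variant of Herman's subharmonicity argument \cite{Her}.

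The proof of Theorem~\ref{th:main} also uses complex analysis, now in the holding times. We first show that a \emph{linear combination} of switching trajectories, of polynomial complexity, brings any function down to a fixed frequency. Cartan's estimate, a familiar tool for quasi-periodic cocycles \cite{GS}, transfers this information to typical trajectories. The outcome is a lower bound $\exp(-t^{1+\varepsilon})$, valid as soon as $t$ exceeds a fixed power of $\Lambda(u)$. This is weaker than exponential, but it forces the frequency to drop. The Markov property then removes the $\varepsilon$. As in \cite{HR,HPRY}, the frequency is controlled along a sequence of stopping times.

Section~\ref{sec:det} contains the deterministic estimates and the proof of Theorem~\ref{th:polar}. In Section~\ref{sec:rand} we construct a Lyapunov function and prove Theorem~\ref{th:main}. Theorem~\ref{th:mode} is proved in Section~\ref{sec:uniq}, and Section~\ref{sec:ex} is devoted to examples.

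\section{Deterministic switching}\label{sec:det}

In this section operators act on $L^2(M;\C)$. The constants $C,c>0$ may depend on $M$, $\kappa$, the fields and the rates, and may change from line to line.

\subsection{Preliminary bounds}

Each $L_i$ is a first-order perturbation of $\kappa\Delta$. It therefore generates a semigroup which is holomorphic in $\re z>0$, and the operators $\e^{zL_i}$ are compact and injective, with dense range. For $0<h\le1$ and $k=1,2$, the operator $\e^{hL_i}$ and its adjoint map $L^2$ to $H^k$ with norm at most $Ch^{-k/2}$.

\begin{lem}\label{lem:basic}
\begin{enumerate}
\item[(a)] If $\re z>0$, then $\|\e^{zL_i}\|\le\exp(C|z|^2/\re z)$.
\item[(b)] Let $J,J'$ be products of operators $\e^{tL_j}$ with $t\ge0$, each of total duration at most $\eta\le1$. Then $\|(J-1)v\|\le C\eta^{k/2}\|v\|_{H^k}$ for $k=1,2$. If $0<|z|^2\le\min(1,K\re z)$, then
\[
\|J\e^{zL_i}J'-\e^{zL_i}\|\le C_K\,\eta/\re z .
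\]
\item[(c)] If a signal spends time $T\geq1$ in state $1$ and time $\eta\le1$ elsewhere, then its solution operator is within $C_T\sqrt\eta$ of $\e^{TL_1}$.
\item[(d)] Every nonzero solution of \eqref{eq:FP} in $H$ satisfies
\[
\Bigl|\frac{\dd}{\dd t}\log\|\rho\|+\kappa\Lambda(\rho)\Bigr|\le C,\qquad
\frac{\dd}{\dd t}\Lambda(\rho)\le C\Lambda(\rho).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from $\re\langle zL_iv,v\rangle\le-\kappa\re z\,\|\nabla v\|^2+C|z|\,\|\nabla v\|\|v\|$.

For (b), write $J=E_q\cdots E_1$ and $J-1=\sum_lE_q\cdots E_{l+1}(E_l-1)$. This gives the case $k=2$, also for adjoints, and $k=1$ follows by interpolation. Splitting off the real time $\re z/2$ and using (a), we see that $\e^{zL_i}$ and its adjoint map $L^2$ to $H^2$ with norm at most $C_K/\re z$. The last bound of (b) follows.

For (c), Duhamel's formula bounds the distance between the solution and $\e^{(T+\eta)L_1}\rho_0$ by $C_T\int\|\rho_s\|_{H^1}\,\dd s$, the integral being over the times spent outside state $1$. By the energy inequality and Cauchy--Schwarz, this is at most $C_T\sqrt\eta\|\rho_0\|$. We conclude with (b).

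The first bound in (d) is the energy identity. For the second, let $w=\rho/\|\rho\|$ and $y=(-\Delta-\Lambda(w))w$. Then
\[
\frac{\dd}{\dd t}\Lambda(\rho)=-2\kappa\|y\|^2-2\langle y,\dv(X_{I_t}w)\rangle\le\frac{\|\dv(X_{I_t}w)\|^2}{2\kappa},
\]
and Poincar\'e's inequality applies.
\end{proof}

The operator $L_i-L_j$ generates the transport of densities by $X_i-X_j$, with no diffusion. We can imitate this transport by taking linear combinations.

\begin{lem}[Cancelling the diffusion]\label{lem:cancel}
Fix $t>0$. For an integer $N\ge t$, let $h=t/N$ and $U=\e^{h^3L_1}+\e^{hL_i}-\e^{hL_j}$. Then $\|U\|\le1+Ch$ and
\[
\|U^Nv-\e^{t(L_i-L_j)}v\|\le C_t\,h\,\|v\|_{H^4}.
\]
\end{lem}

\begin{proof}
Set $B=L_i-L_j$ and $D=\e^{hL_i}-\e^{hL_j}$. Two applications of Duhamel's formula give, in operator norm,
\[
D=\int_0^h\e^{(h-s)\kappa\Delta}B\,\e^{s\kappa\Delta}\,\dd s+O(h).
\]
Hence $\|D\|\le C\sqrt h$. Since $B+B^*$ is bounded, the substitution $s\mapsto h-s$ in the adjoint shows that $\|D+D^*\|\le Ch$. So $\|1+D\|^2=\|1+D+D^*+D^*D\|\le1+Ch$. By Lemma~\ref{lem:basic}(b), $U=\e^{h^3L_1}(1+D)+O(h^2)$, which proves the first claim.

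Taylor's formula gives $\|Uv-\e^{hB}v\|\le Ch^2\|v\|_{H^4}$. The group $\e^{sB}$ is locally bounded on $H^4$, so the second claim follows by telescoping.
\end{proof}

\subsection{Lowering the frequency}

We call an operator \emph{$(m,K)$-elementary} if it is a sum of at most three terms $\pm\e^{zL_i}$ with
\[
\re z\ge m^{-8}\qquad\text{and}\qquad|z|^2\le\min(1,K\re z).
\]
The following lemma is the only place where Assumption~\ref{hyp:short} is used directly.

\begin{lem}\label{lem:descent}
Under Assumption~\ref{hyp:short}, there is $K\ge2$ with the following property. If $\|u\|=1$ and $K\le\Lambda(u)<\infty$, then there are $N\le\Lambda(u)^3$ operators $U_k$, all $(\Lambda(u),K)$-elementary, such that $v=U_N\cdots U_1u$ satisfies
\[
\prod_{k}\max(1,\|U_k\|)\le K,\qquad\|v\|\ge1/K,\qquad\Lambda(v)\le(1-1/K)\Lambda(u).
\]
\end{lem}

\begin{proof}
Suppose that $u_n$ is a counterexample for $K=n$, and let $\hbar=\hbar_n=\Lambda(u_n)^{-1/2}\to0$. We use semiclassical measures; see \cite{Zwo}, Chapters~5 and~14. Say that a bounded sequence $w_n$ \emph{has measure $\mu$} if
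\[
\langle\operatorname{Op}_\hbar(a)w_n,w_n\rangle\to\int a\,\dd\mu\qquad\text{for all }a\in C_c^\infty(T^*M),
\]
and if in addition $\limsup_n\|\mathbf 1_{(R,\infty)}(-\hbar^2\Delta)w_n\|\to0$ as $R\to\infty$. In that case $\|w_n\|^2\to\mu(T^*M)$. After extraction, $u_n$ has a probability measure $\mu_0$ with $\int|\xi|^2\,\dd\mu_0\le1$. The support of $\mu_0$ therefore contains a covector of length at most $1$. We now describe three operations on a sequence $w_n$ with measure $\mu$.

\emph{Transport.} The operator $\e^{t(L_i-L_j)}$ is composition with a diffeomorphism followed by multiplication by a positive smooth function. It thus moves the support of $\mu$ by the cotangent lift of the flow of $X_i-X_j$. Apply Lemma~\ref{lem:cancel} with $N=\lceil\hbar^{-5}\rceil$. On the spectral subspace $\{-\hbar^2\Delta\le R\}$ the error is $O(R^2\hbar)$, and $\|U\|^N$ is bounded. So $U^Nw_n$ has the same measure as $\e^{t(L_i-L_j)}w_n$. Negative times are obtained by exchanging $i$ and $j$.

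\emph{Geodesic flow.} Let $z=\ii t\hbar+s\hbar^2$, where $t\in\R$ and $s>0$ are fixed. By Lemma~\ref{lem:basic}(a), $w_n(r)=\e^{rzL_1}w_n$ is bounded uniformly in $r\in[0,1]$, and $\hbar^2\Delta w_n(1)$ is bounded too. The symbolic calculus gives
\[
\frac{\dd}{\dd r}\langle\operatorname{Op}_\hbar(a)w_n(r),w_n(r)\rangle
=\langle\operatorname{Op}_\hbar(\kappa t\,\mathcal Ha+\phi a)w_n(r),w_n(r)\rangle+O(\hbar).
\]
Here $\mathcal H$ is the Hamiltonian vector field of $|\xi|^2$, and $\phi=2t\langle\xi,X_1\rangle-2\kappa s|\xi|^2$ is real. Letting $a$ depend on $r$ and solve $\partial_ra+\kappa t\,\mathcal Ha+\phi a=0$, we find that the measure of $w_n(1)$ is the image of $\mu$ under the geodesic flow, multiplied by a positive density.

\emph{Heat flow.} For $t=0$, the same computation gives the measure $\e^{-2\kappa s|\xi|^2}\mu$.

By Assumption~\ref{hyp:short}, finitely many operations of the first two kinds lead from $\mu_0$ to a measure $\mu$ whose support meets $\{|\xi|<1\}$. We finish with a heat step and call the result $v_n$. Then $\|v_n\|$ has a positive limit and, since $\hbar^2\Delta v_n$ is bounded,
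\[
\frac{\Lambda(v_n)}{\Lambda(u_n)}\longrightarrow
\frac{\int|\xi|^2\e^{-2\kappa s|\xi|^2}\,\dd\mu}{\int\e^{-2\kappa s|\xi|^2}\,\dd\mu}.
\]
This is smaller than $1$ if $s$ is large. We have used $O(\hbar^{-5})$ operators, and $\prod\max(1,\|U_k\|)$ is bounded. Their times satisfy $\re z\ge c\hbar^{15}$, $|z|^2\le C\re z$ and $z\to0$. So $u_n$ is not a counterexample for large $n$.
\end{proof}

We fix this $K$ from now on. Let $m$ be large, $\|u\|=1$ and $\Lambda(u)\le m$. Iterating the lemma at most $K\log m$ times, we get $N\le m^4$ operators $U_k$, all $(m,K)$-elementary, such that
\begin{equation}\label{eq:descent}
v=U_N\cdots U_1u,\qquad\prod_k\max(1,\|U_k\|)\le m^C,\qquad\|v\|\ge m^{-C},\qquad\Lambda(v)\le K .
\end{equation}

\subsection{Signals with a dominant state}

\begin{lem}\label{lem:cone}
Let $L$ be $L_1$ or $\Delta$, and let $\mathcal K$ be a compact set of unit vectors. There are a bounded operator $P$ and constants $T\ge1$ and $\delta_0,\delta,c>0$ such that $\|Pv\|\ge2\delta_0$ on $\mathcal K$ and the following holds. If $\|A_k-\e^{TL}\|\le\delta$ for $1\le k\le n$, then there is an operator $\Pi$, depending continuously on the $A_k$, such that
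\[
\|\Pi-P\|\le\delta_0\qquad\text{and}\qquad\|A_n\cdots A_1v\|\ge c^n\|\Pi v\|\quad\text{for all }v .
\]
\end{lem}

\begin{proof}
We use Keldysh's theorem (\cite{GK}, Chapter~V): a relatively compact perturbation of a self-adjoint operator whose resolvent lies in a Schatten class has a complete system of generalised eigenvectors. It applies to $L^*$. Hence the kernels of the spectral projections of $L$ onto $\{\re z>-R\}$ decrease to $\{0\}$ as $R\to\infty$. By compactness, one of these projections, say $P$, does not vanish on $\mathcal K$. This determines $\delta_0$.

Since the semigroup is holomorphic, we can choose $T$ so large that $E=\e^{TL}$ satisfies
\[
\|(E|_{\operatorname{ran}P})^{-1}\|\,\|E(1-P)\|\le1/2 .
\]
Let $\Gamma=P\Gamma(1-P)$ with $\|\Gamma\|\le\delta_0$, and let $\|A-E\|\le\delta$. The restriction $D$ of $(P+\Gamma)A$ to $\operatorname{ran}P$ equals $E|_{\operatorname{ran}P}+O(\delta)$. For small $\delta$ it has a uniformly bounded inverse, and
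\[
(P+\Gamma)A=D(P+\Gamma'),\qquad\Gamma'=D^{-1}(P+\Gamma)A(1-P),
\]
with $\|\Gamma'\|\le\delta_0/2+O(\delta)\le\delta_0$. Starting from $\Gamma=0$ and iterating, we get $PA_n\cdots A_1=D_n\cdots D_1\Pi$, where $\Pi$ is as required.
\end{proof}

\subsection{Proof of Theorem~\ref{th:polar}}

The equation is well posed for complex $\kappa$ with $\re\kappa>0$. Its solution is holomorphic in $\kappa$ and satisfies $\|\rho^\kappa_t\|\le\exp(t\|b\|_\infty^2/(4\re\kappa))\|u\|$. So the functions $f_n(\kappa)=n^{-1}\log\|\rho^\kappa_n\|$ are subharmonic and locally uniformly bounded above.

Apply Lemma~\ref{lem:cone} with $L=\Delta$ and $\mathcal K=\{u/\|u\|\}$. By Duhamel's formula, for large real $\kappa$ the solution operator over any time interval of length $T/\kappa$ is within $C\|b\|_\infty/\kappa\le\delta$ of $\e^{T\Delta}$. For such $\kappa$ we have $\|\rho^\kappa_{nT/\kappa}\|\ge\delta_0c^n\|u\|$, so $f=\limsup_nf_n$ is finite at $\kappa$.

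By the Brelot--Cartan theorem, the upper semicontinuous regularisation $f^*$ of $f$ is subharmonic and equals $f$ outside a polar set. As $f^*\not\equiv-\infty$, the set $\{f^*=-\infty\}$ is also polar (\cite{Ran}, Sections~3.4 and~3.5). The theorem follows.\qed

\section{Random switching}\label{sec:rand}

Throughout this section Assumption~\ref{hyp:short} is in force. We take $P,T,\delta_0,\delta$ from Lemma~\ref{lem:cone}, with $L=L_1$ and $\mathcal K=\{v:\|v\|=1,\ \Lambda(v)\le K\}$.

Let $T_k$ be the time of the $k$th jump of $I$ into state $1$. The pieces of trajectory between consecutive times $T_k$ are called \emph{loops}. They are i.i.d., and their durations and numbers of jumps have an exponential moment. The \emph{word} of a piece of trajectory is the sequence of states that it visits. Given the word, the holding times are independent and exponentially distributed.

\subsection{Small values of holomorphic functions}

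\begin{lem}\label{lem:cartan}
Let $B\ge1$. Let $f$ be holomorphic with values in a Hilbert space, and suppose that $\|f\|\le\e^B$ on its domain and $\|f(s_0)\|\ge\e^{-B}$. The following holds with an absolute constant $C$.
\begin{enumerate}
\item[(a)] If the domain is $\{|s|<1+\epsilon\}$ with $0<\epsilon\le1$, and $s_0=\ii$, then $\|f(s)\|\ge\e^{-CB/\epsilon}$ for some $s\in[-1,1]$.
\item[(b)] If the domain is the complex $\frac12$-neighbourhood of a real interval of length $\ell\ge1$ containing $s_0$, then for $R\ge1$ the points of this interval where $\|f\|\le\exp(-\e^{C\ell}BR)$ form a set of measure at most $\e^{-R}$.
\end{enumerate}
\end{lem}

\begin{proof}
Pairing with a unit vector and normalising, we may assume that $f$ is scalar, $|f|\le1$ and $|f(s_0)|\ge\e^{-2B}$. Cartan's estimate (\cite{Lev}, Lecture~11) reads as follows. If $|f|\le1$ on a disc $D(x,r)$ and $\sup_{D(x,r/2)}|f|\ge\e^{-B'}$, then for $R\ge1$ one has $|f|\ge\e^{-CB'R}$ on $D(x,r/2)$, outside a union of discs whose radii add up to at most $r\e^{-R}$.

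In case (a), the three circles theorem gives $\sup_{D(0,1/2)}|f|\ge\e^{-CB/\epsilon}$, and we apply Cartan's estimate on the unit disc with $R=2$.

In case (b), Cartan's estimate with a fixed large $R$ transfers a lower bound on the supremum over $D(x,1/4)$ to $D(x',1/4)$, for $x,x'$ in the interval with $|x-x'|\le1/4$. Each transfer multiplies the exponent by a constant. So every such supremum is at least $\exp(-\e^{C\ell}B)$. We cover the interval by $C\ell$ of these discs and apply the estimate on each, with $R+\log(C\ell)$ in place of $R$.
\end{proof}

\subsection{Low modes are created in polynomial time}

\begin{lem}\label{lem:prefix}
There is $\beta\ge5$ such that, for every integer $m\ge2$, every unit vector $u$ with $\Lambda(u)\le m$, every initial state and every operator $\Pi$ with $\|\Pi-P\|\le\delta_0$,
\[
\p\bigl(\|\Pi S_{T_{m^5}}u\|\le\exp(-m^\beta)\bigr)\le C\e^{-m}.
\]
\end{lem}

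\begin{proof}
We may assume that $m$ is large. Let $U_1,\dots,U_N$ and $v$ be as in \eqref{eq:descent}. Call a piece of trajectory \emph{rich} if, for each $i\in F$, it contains a visit to $i$ whose holding time lies in $[1,2]$. A group of $|F|$ loops is rich with positive probability. Hence, outside an event of probability $C\e^{-m}$, the trajectory up to $T_{m^5}$ has the following properties: its duration and its number of jumps are at most $Cm^5$, and it can be cut at jump times into $N$ rich pieces followed by a remainder.

We condition on the word $(i_1,\dots,i_q)$, where $q\le Cm^5$. Let $\mathcal A\subset(0,\infty)^q$ be the set of holding times $\tau$ for which the above properties hold, and set
\[
f(z)=\Pi\,\e^{z_qL_{i_q}}\cdots\e^{z_1L_{i_1}}u .
\]

\emph{Step 1: a good complex point.} Fix $\tau\in\mathcal A$ and let $\eta=m^{-C_0}$, with $C_0$ large. Consider a term $\pm\e^{zL_i}$ of $U_k$. In the $k$th rich piece, select a visit to $i$ with holding time in $[1,2]$. Replace that holding time by $z$, and replace every other holding time $\tau_l$ of the piece by $\eta\tau_l$. By Lemma~\ref{lem:basic}(b), the resulting product is within $C\eta m^{13}$ of $\e^{zL_i}$. Doing so for each term gives operators $U_k'$ with $\|U_k'-U_k\|\le C\eta m^{13}$. Let $J$ be the product over the remainder, with holding times $\eta\tau_l$.

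By \eqref{eq:descent} and Lemma~\ref{lem:basic}(b),
\[
\|JU_N'\cdots U_1'u-v\|\le m^C\bigl((1+C\eta m^{13})^N-1\bigr)+C(\eta m^5)^{1/2}\|v\| .
\]
On the other hand, $\|\Pi v\|\ge\delta_0\|v\|\ge\delta_0m^{-C}$. For $C_0$ large enough we thus have $\|\Pi JU_N'\cdots U_1'u\|\ge m^{-C}$. This vector is a sum of at most $3^N$ terms of the form $\pm f(z)$. So there is a point $z^0$ with
\[
\|f(z^0)\|\ge\exp(-m^C).
\]
For each $l$, either $z^0_l=\eta\tau_l$, or else $\tau_l\in[1,2]$, $|z_l^0|\le1$ and $\re z_l^0\ge m^{-8}$.

\emph{Step 2: a good real point.} Let $z_l(s)=|z^0_l|\exp(s\arg z^0_l)$, so that $z(\ii)=z^0$. On the disc $|s|<1+cm^{-8}$ we have $|\arg z_l(s)|\le\pi/2-cm^{-8}$ and $|z_l(s)|\le C|z_l^0|$. By Lemma~\ref{lem:basic}(a), $\|f(z(s))\|\le\exp(m^C)$ there. Lemma~\ref{lem:cartan}(a) yields a point $\tau^0\in(0,\infty)^q$ with
\begin{equation}\label{eq:real}
\|f(\tau^0)\|\ge\exp(-m^C),\qquad\max_l|\log\tau_l^0-\log\tau_l|\le C\log m .
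\end{equation}

\emph{Step 3: typical points.} We work in the coordinates $x_l=\log\tau_l$. Let $Q$ be a cube of the unit lattice which meets $\mathcal A$. By \eqref{eq:real}, $Q$ lies in a cube of half-side $\ell=C\log m$ centred at a point $x^0=\log\tau^0$. For $|\vartheta|_\infty=1$, the function $s\mapsto f(\exp(x^0+s\vartheta))$ is bounded by $\exp(m^C)$ on the $\frac12$-neighbourhood of $[0,\ell]$, again by Lemma~\ref{lem:basic}(a).

We apply Lemma~\ref{lem:cartan}(b) with $R=m^6$ on each of these rays and integrate in polar coordinates. If $\beta$ is large enough, the part of $Q$ where $\|f\|\le\exp(-m^\beta)$ has volume at most $q2^q\ell^{q-1}\e^{-m^6}$.

Each $x_l$ has a density of the form $a\e^x\exp(-a\e^x)$. The suprema of this density over the intervals $[k,k+1]$, $k\in\mathbb Z$, have a sum bounded by $C$. Summing over $Q$, we find that the conditional probability that $\tau\in\mathcal A$ and $\|f(\tau)\|\le\exp(-m^\beta)$ is at most $(C\ell)^q\e^{-m^6}\le C\e^{-m}$.
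\end{proof}

\subsection{An almost exponential lower bound}

\begin{prop}\label{prop:almost}
For every $\varepsilon>0$ there are $C,c>0$ such that, for every unit vector $u$, every initial state and every $t\ge(1+\Lambda(u))^\beta$,
\[
\p\bigl(\|S_tu\|\le\exp(-t^{1+\varepsilon})\bigr)\le C\exp(-t^c).
\]
\end{prop}

It matters for the sequel that $\beta$ does not depend on $\varepsilon$.

\begin{proof}
We may assume that $t$ is large. Let $n=\lceil t\rceil$ and $m=\lfloor n^{1/\beta}\rfloor\ge\Lambda(u)$, and set $u'=S_{T_{m^5}}u$. Outside an event of probability $C\e^{-m}$, we have $T_{m^5}\le Cn$ and so $\|u'\|\le\e^{Cn}$.

The trajectory after $T_{m^5}$ is independent of $u'$. We cut it into blocks, in each of which the chain spends time exactly $T$ in state $1$, and we keep the first $n$ blocks. On the clock which counts the time spent in state $1$, the excursions away from $1$ occur at the points of a Poisson process. Condition on these points and on the words of the excursions. The holding times $\tau=(\tau_1,\dots,\tau_q)$ within the excursions are then independent exponential variables. Let $G(\tau)$ be the solution operator over the $n$ blocks.

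Let $R\ge2$. Outside an event of probability $C\e^{-cn}+Cn\e^{-cR}$,
\begin{equation}\label{eq:regular}
q\le Cn,\qquad\sum_l\tau_l\le Cn,\qquad\text{the excursions in each block last at most }R\text{ in total.}
\end{equation}
Set $\e^\ell=C_1R$ with $C_1$ large. If \eqref{eq:regular} holds, Lemma~\ref{lem:basic}(c) shows that $G(\e^{-\ell}\tau)$ is a product of $n$ operators, each within $\delta$ of $\e^{TL_1}$. Lemma~\ref{lem:cone} gives
\[
\|G(\e^{-\ell}\tau)u'\|\ge c^n\|\Pi u'\|,
\]
where $\Pi$ depends only on the trajectory after $T_{m^5}$. By independence, we may apply Lemma~\ref{lem:prefix} to this $\Pi$. Outside a further event of probability $C\e^{-m}$, we get
\begin{equation}\label{eq:anchor}
\|G(\e^{-\ell}\tau)u'\|\ge\e^{-Cn}.
\end{equation}

We now condition also on $u'$, with $\|u'\|\le\e^{Cn}$. Suppose that $\tau$ satisfies \eqref{eq:regular} and \eqref{eq:anchor}. The function $s\mapsto G(\e^s\tau)u'$ is bounded by $\e^{Cn}$ on the $\frac12$-neighbourhood of $[-\ell,1]$. By Lemma~\ref{lem:cartan}(b), there is $C_2$ such that
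\[
\operatorname{Leb}\bigl\{s\in[-1,1]:\|G(\e^s\tau)u'\|\le\exp(-nR^{C_2})\bigr\}\le\e^{-R}.
\]
Let $\mathcal B$ be the set of those $\tau$ which satisfy \eqref{eq:regular}, \eqref{eq:anchor} and $\|G(\tau)u'\|\le\exp(-nR^{C_2})$. For every $y\in(0,\infty)^q$, the set $\{s\in[0,1/n]:\e^sy\in\mathcal B\}$ has measure at most $\e^{-R}$. Indeed, if it contains a point $s_1$, then the last bound applies to $\tau=\e^{s_1}y$.

The density of $\tau$ is decreasing in each coordinate, so $\p(\e^s\tau\in\mathcal B)\ge\e^{-qs}\p(\tau\in\mathcal B)$ for $s\ge0$. Integrating over $s\in[0,1/n]$ and using $q\le Cn$, we obtain
\[
\p(\tau\in\mathcal B)\le Cn\e^{-R}.
\]

On the good events, the last block ends at a time $t'\in[t,Cn]$, and $\|S_tu\|\ge\e^{-Cn}\|S_{t'}u\|$. Altogether,
\[
\p\bigl(\|S_tu\|\le\exp(-Cn-nR^{C_2})\bigr)\le C\e^{-m}+Cn\e^{-cR}.
\]
It remains to choose $R=n^{\varepsilon/(2C_2)}$.
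\end{proof}

\subsection{Construction of a Lyapunov function}

We show that $V=1+\Lambda$ satisfies a strong drift condition at a suitable random time.

\begin{lem}\label{lem:lyap}
For every $u\in H\setminus\{0\}$ with $V(u)<\infty$ and every initial state, there is a stopping time $\sigma\ge1$ such that, for all $p\ge1$,
\[
\E\,V(S_\sigma u)^p\le C_pV(u)^{p/2},\qquad\E\int_0^\sigma V(S_su)^p\,\dd s\le C_pV(u)^{3\beta p}.
\]
\end{lem}

\begin{proof}
Write $\Lambda_s=\Lambda(S_su)$, $t_0=V(u)^\beta$ and $\varepsilon=1/(2\beta)$. By Lemma~\ref{lem:basic}(d) and Proposition~\ref{prop:almost}, applied with $\varepsilon/2$,
\[
\p\Bigl(\int_0^t\Lambda_s\,\dd s>t^{1+\varepsilon}\Bigr)\le C\exp(-t^c)\qquad\text{for }t\ge t_0 .
\]
Let $N$ be the smallest integer such that $N\ge2t_0$ and $\int_0^N\Lambda_s\,\dd s\le N^{1+\varepsilon}$. Then $\E N^r\le C_rV(u)^{\beta r}$ for every $r>0$.

Some $s\in[N/2,N]$ satisfies $\Lambda_s\le2N^\varepsilon\le4s^\varepsilon$. Hence the stopping time
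\[
\sigma=\inf\{s\ge t_0:\Lambda_s\le4s^\varepsilon\}
\]
is at most $N$, and $V(S_\sigma u)\le5N^\varepsilon$. This gives the first bound. By the second inequality of Lemma~\ref{lem:basic}(d), we have $\Lambda_s\le\Lambda_0+C\int_0^N\Lambda_r\,\dd r\le CN^2$ for $s\le N$. This gives the second bound.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}

We start with (ii). Iterating Lemma~\ref{lem:lyap} with the strong Markov property, we get stopping times $\sigma_k\ge k$. By Jensen's inequality, the numbers $x_k=\E V(S_{\sigma_k}u)^p$ satisfy $x_{k+1}\le C_px_k^{1/2}$. So $\limsup_kx_k\le C_p^2$, for every $p$. The second bound of the lemma then shows that
\[
\limsup_{k\to\infty}\E\int_{\sigma_k}^{\sigma_{k+1}}V(S_su)^p\,\dd s
\]
is bounded independently of $u$. This implies \eqref{eq:moments}.

The sublevel sets of $\Lambda$ are compact in $\mathrm P(H)$, so the Krylov--Bogoliubov argument provides an invariant measure. By smoothing, every invariant measure $\pi$ is carried by $\{\Lambda<\infty\}$. Applying \eqref{eq:moments} and Fatou's lemma to the bounded function $\Lambda^p\wedge R$, and letting $R\to\infty$, we get $\int\Lambda^p\,\dd\pi\le C_p$.

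For (i), we need one more observation. Let $H_u$ be the smallest closed invariant subspace containing $u$.

\begin{lem}\label{lem:escape}
If a closed subspace $W$ does not contain $H_u$, then $\p(S_{T_n}u\in W)\to0$ as $n\to\infty$.
\end{lem}

\begin{proof}
There is $g\in\mathcal T$ with $gu\notin W$. With probability tending to $1$, the word up to time $T_n$ contains the word of $g$ as a subsequence. Given such a word, the class of $S_{T_n}u$ modulo $W$ is an analytic function of the holding times. It is continuous up to the boundary of the orthant, and it takes the value $gu$ modulo $W$ at some point of the closed orthant. It therefore vanishes only on a null set.
\end{proof}

Let $A_k$ be the solution operator over the $k$th loop, let $\Phi_n=A_n\cdots A_1$, and let $\theta$ be the shift on the sequence $\omega$ of loops. The $A_k$ are i.i.d.\ compact operators with $\E\log^+\|A_1\|<\infty$. Ruelle's theorem \cite{Rue} states that, almost surely, $n^{-1}\log\|\Phi_nv\|$ converges for every $v$. The limit is either $-\infty$ or one of the deterministic exponents $\gamma_1>\gamma_2>\cdots$, which have no finite accumulation point. If there is a finite exponent, then the vectors whose limit is smaller than $\gamma_1$ form a closed subspace $W(\omega)$ of finite positive codimension.

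Let $\bar T$ be the mean duration of a loop. Since $T_n/n\to\bar T$ and $\e^{-Ct}\|S_tu\|$ is non-increasing, the corresponding limits exist in continuous time, and are obtained by dividing by $\bar T$.

Apply this to the restriction of the $A_k$ to $H_u$. That space contains a nonzero smooth function. So \eqref{eq:moments}, Lemma~\ref{lem:basic}(d) and Fatou's lemma show that its top exponent satisfies $\gamma_1(H_u)\ge-C$, with $C$ independent of $u$.

If $S_tu$ has a rate smaller than $\gamma_1(H_u)/\bar T$, then $S_{T_{n+1}}u\in W(\theta^n\omega)$ for all $n$. This proper subspace of $H_u$ is independent of $S_{T_{n+1}}u$, and its law does not depend on $n$. By Lemma~\ref{lem:escape} and dominated convergence, the event has probability zero. Thus $\lambda(u)=\gamma_1(H_u)/\bar T$. The number $\gamma_1(H_u)$ is one of the exponents on $H$ and is at least $-C$, so $\lambda$ takes finitely many values.

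Finally, suppose that $S_tu$ is a difference of probability densities. By Kantorovich duality and parabolic smoothing,
\[
\|S_tu\|^2\le\mathcal W_1\,\|\nabla S_tu\|_\infty\le C\,\mathcal W_1\,\|S_{t-1}u\| .
\]
Since also $\mathcal W_1\le Cd_{\mathrm{TV}}\le C\|S_tu\|$, both distances have the rate $\lambda(u)$.\qed

\section{Uniqueness of the invariant measure}\label{sec:uniq}

We now suppose that Assumptions~\ref{hyp:short} and~\ref{hyp:irr} hold, and we keep the notation $A_k,\Phi_n,W$ for the operators on $H$. Because $\gamma_1$ is finite, we can adapt the arguments of Furstenberg and of Guivarc'h and Raugi for random matrices; see \cite{BL}, Chapters~II and~III of Part~A.

\subsection{Limits of normalised products}

\begin{lem}\label{lem:rankone}
Let $(B_k)$ be i.i.d.\ copies of $A_1$, or i.i.d.\ copies of $A_1^*$. The chain $[v]\mapsto[B_kv]$ has an invariant probability measure $\nu$, and $\nu$ gives no mass to any proper closed subspace. Almost surely, all norm limit points of $B_1\cdots B_n/\|B_1\cdots B_n\|$ have rank one and the same range. If such limit points exist almost surely, then this range has law $\nu$.
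\end{lem}

\begin{proof}
Choose $v$ uniformly on the unit sphere of $W(\theta^n\omega)^\perp$. Its law does not depend on $n$, and it is independent of $A_1,\dots,A_n$. The vector $A_1^*\cdots A_n^*v$ lies in the finite-dimensional space $W(\omega)^\perp$. So the laws of the adjoint chain started from $[v]$ are tight, and that chain has an invariant measure. An i.i.d.\ sequence of adjoints has the same top exponent $\gamma_1$, so we may exchange the roles of $A_1$ and $A_1^*$.

The adjoints have no nontrivial closed invariant subspace either, and the proof of Lemma~\ref{lem:escape} applies to them. For a proper closed subspace $W'$ we get
\[
\nu(W')=\int\p(B_n\cdots B_1v\in W')\,\nu(\dd v)\longrightarrow0 .
\]
In particular, the image measure $\Phi\nu$ is defined for every bounded operator $\Phi\ne0$, and it depends continuously on $\Phi$.

For $f$ bounded and continuous, $Z_n=\int f\,\dd(B_1\cdots B_n\nu)$ is a bounded martingale, so $\sum_n\E(Z_{n+k}-Z_n)^2<\infty$ for each $k$. It follows that, almost surely, $\int f\,\dd(B_1\cdots B_ng\nu)$ has the same limit as $Z_n$ for almost every $g$ under the law of $B_1\cdots B_k$. Let $f$ run through a countable family which determines measures. We find that, for a limit point $\Phi$, the measure $\Phi\nu$ does not depend on $\Phi$, and $\Phi g\nu=\Phi\nu$ for almost every such $g$. Note that $\Phi g\ne0$, since $g$ has dense range.

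Every word is a subsequence of the word of finitely many loops. By Lemma~\ref{lem:basic}(b) and continuity, the identity $\Phi g\nu=\Phi\nu$ therefore holds for every $g$ with $\Phi g\ne0$ in the closure of $\R_+\mathcal T$ (or of $\R_+\mathcal T^*$ in the adjoint case). This closure contains an operator $g_1$ of rank one. By irreducibility, it contains an element $g'$ with $\Phi g'g_1\ne0$. So $\Phi\nu$ is a Dirac mass. As $\nu$ charges no proper closed subspace, $\Phi$ has rank one. The last claim follows from $\E Z_n=\int f\,\dd\nu$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:mode}}

We first show that the codimension $r$ of $W$ equals $1$. Extend the i.i.d.\ sequence $(A_k)$ to $k\in\mathbb Z$. The two-sided multiplicative ergodic theorem \cite{LL} provides a measurable splitting $H=E(\omega)\oplus W(\omega)$ with $A_1E(\omega)=E(\theta\omega)$. All singular values of $\Phi_n|_E$ have exponential rate $\gamma_1$, and $\|\Phi_n|_W\|$ has a smaller rate.

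Let $Q(\omega)$ be the projection onto $E$ along $W$. By tightness and Egorov's theorem, there is a set $\Omega_0$ of positive probability on which $Q$ stays in a norm-compact set and $\|\Phi_n(1-Q)\|/\|\Phi_n\|\to0$ uniformly. We have
\[
\Phi_n(\omega)=Q(\theta^n\omega)\Phi_n(\omega)Q(\omega)+\Phi_n(\omega)(1-Q(\omega)),
\]
and $Q$ has finite rank. Hence, for almost every $\omega$, the normalised operators $\Phi_n(\omega)$ are relatively compact along the times with $\theta^n\omega\in\Omega_0$. The same is true of $\Phi_n(\theta^{-n}\omega)$ along the times with $\theta^{-n}\omega\in\Omega_0$.

Lemma~\ref{lem:rankone} thus yields two random lines. The first, spanned by a unit vector $e(\omega)\in E(\omega)$, is the limiting range of $A_0A_{-1}\cdots A_{1-n}$. It satisfies $[A_1e(\omega)]=[e(\theta\omega)]$. The second, spanned by $\zeta(\omega)$, is the limiting range of $\Phi_n^*$. These lines are independent and their laws charge no hyperplane. So $\langle\zeta,e\rangle\ne0$ almost surely.

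Consider
\[
\varphi=r\log\|A_1e\|-\log|\det(A_1|_E)| .
\]
Both logarithms have an integrable positive part, and their Birkhoff averages tend to $\gamma_1$ and $r\gamma_1$. So $\varphi$ is integrable with mean zero. By Atkinson's recurrence theorem \cite{Atk}, for almost every $\omega\in\Omega_0$ there are infinitely many $n$ such that $\theta^n\omega\in\Omega_0$ and the Birkhoff sum
\[
\sum_{k<n}\varphi(\theta^k\omega)=\log\frac{\|\Phi_ne\|^r}{|\det(\Phi_n|_E)|}
\]
lies in $[-1,1]$. Along a subsequence of these times, $\Phi_n/\|\Phi_n\|$ converges to an operator of rank one with kernel $\zeta^\perp$, which does not contain $e$. If $r\ge2$, the right-hand side then tends to $+\infty$. This is a contradiction, so $r=1$.

Since $H_u=H$ for every $u\ne0$, the function $\lambda$ is constant. Given $u,v\ne0$, the proof of Theorem~\ref{th:main} shows that almost surely neither $S_{T_1}u$ nor $S_{T_1}v$ lies in the hyperplane $W$. So $S_{T_1}(u-cv)\in W$ for some $c\ne0$. The claimed bound follows for every $\gamma\in(0,(\gamma_1-\gamma_2)/\bar T)$, where $\gamma_2=-\infty$ if there is no second exponent.

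For two arbitrary initial conditions, run the discrete components independently until they meet, and together afterwards. The distance between the two projective processes then tends to $0$ almost surely. Taking one of them stationary, we obtain convergence in law, and hence uniqueness.\qed

\section{Examples}\label{sec:ex}

\subsection{A generic pair of vector fields}

Let $Y=X_1-X_2$, and identify vectors with covectors. Along the cotangent lift of $Y$ one has $\frac{\dd}{\dd t}|\xi|^2=-2\langle\nabla_\xi Y,\xi\rangle$. Along a geodesic $x(t)$ one has $\frac{\dd}{\dd t}\langle Y,\dot x\rangle=\langle\nabla_{\dot x}Y,\dot x\rangle$. Assumption~\ref{hyp:short} therefore holds as soon as
\[
\langle Y,\dot x\rangle\text{ is constant along no unit-speed geodesic.}
\]

Let $d=\dim M$. The first $2d$ derivatives of $\langle Y,\dot x\rangle$ at $t=0$ define a map from the unit sphere bundle, of dimension $2d-1$, to $\R^{2d}$. Its value at any given point can be prescribed by the choice of $Y$. By transversality, this map has no zero for an open dense set of fields $Y$.

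If $d\ge2$, the same holds among divergence-free fields. Indeed, take coordinates in which the geodesic is the $x_1$-axis and the volume is Lebesgue measure. A cut-off of the stream function $x_2\psi(x_1)$ then produces a field equal to $\psi\,\partial_1$ on the axis near the origin.

\subsection{Alternating sine shears}

We check Assumption~\ref{hyp:short} for \eqref{eq:shear} on $(\R/2\pi\mathbb Z)^2$. Here $Y=(\sin y,-\sin x)$, and its cotangent lift acts by
\[
\dot\xi=(\xi_2\cos x,\,-\xi_1\cos y).
\]
At the fixed point $(0,0)$ this is a rotation. At the fixed point $(0,\pi)$ it contracts the direction $(1,-1)$.

A covector with irrational slope can be carried arbitrarily close to any point by the geodesic flow. We carry it near $(0,0)$, rotate it to an irrational slope close to $-1$, carry it near $(0,\pi)$ and contract it. In this way it becomes as short as we like. This settles every $\mathcal G$-orbit on which the slope is not constant, since orbits are path connected.

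On an orbit with constant slope, $\xi_1^2\cos y+\xi_2^2\cos x$ vanishes identically. If $\xi_2=0$, then $\cos y=0$ on the orbit. This is impossible, because the geodesic flow changes $x$ freely and $Y$ then changes $y$. The case $\xi_1=0$ is excluded in the same way. In the remaining case,
\[
\frac{\dd}{\dd t}|\xi|^2=2\xi_1\xi_2(1+\xi_2^2/\xi_1^2)\cos x ,
\]
which is nonzero somewhere on the initial geodesic. So Theorem~\ref{th:main} applies to \eqref{eq:shear}, for every $\kappa>0$ and all switching rates.

\subsection{Pierrehumbert's model with four phases}

Let us switch, with arbitrary irreducible rates, between the eight fields
\[
(\sin(y-\alpha),0),\qquad(0,\sin(x-\alpha)),\qquad\alpha\in\{0,\tfrac\pi2,\pi,\tfrac{3\pi}2\}.
\]
They include the fields $X_1,X_2$ of \eqref{eq:shear}, so Assumption~\ref{hyp:short} holds. We now verify Assumption~\ref{hyp:irr}, so that Theorem~\ref{th:mode} applies for every $\kappa>0$.

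\emph{Irreducibility.} Consider the complexification of a nonzero closed invariant subspace. The fields come in opposite pairs, so by Trotter's formula it is invariant under $\e^{t\Delta}$. It therefore contains a nonzero trigonometric polynomial, and its trigonometric polynomials are preserved by $\e^{\pm\ii y}\partial_x$ and $\e^{\pm\ii x}\partial_y$.

Applying high powers of $\e^{\ii y}\partial_x$ and $\e^{\ii x}\partial_y$ in a suitable order, we get a nonzero polynomial whose frequencies all lie in the open positive quadrant. Polynomials in $\partial_x^2=(\e^{\ii y}\partial_x)(\e^{-\ii y}\partial_x)$ and $\partial_y^2$ then isolate a single Fourier mode $k$. Our operators change $k_2$ by $\pm1$ when $k_1\ne0$, and $k_1$ by $\pm1$ when $k_2\ne0$. These moves connect $\mathbb Z^2\setminus\{0\}$, so the subspace is $H$.

\emph{Proximality.} Let $P_0$ be the orthogonal projection onto the span of $\cos y$ and $\sin y$. It commutes with $L_1$. An eigenfunction $w$ of $L_1$ has an eigenvalue with real part $-\kappa\Lambda(w)$, and no nonzero combination of $\e^{\pm\ii x}$ is an eigenfunction. Hence $\e^{\kappa t}\e^{tL_1}\to P_0$ in norm on $H$.

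Let $g=\e^{s_3L_2}\e^{s_2L_1}\e^{s_1L_2}$. It commutes with $(x,y)\mapsto(-x,-y)$, so $P_0gP_0$ is diagonal in the basis $(\cos y,\sin y)$. The two diagonal entries tend to $1$ as $s\to0$, and their difference is twice the coefficient of $\e^{-\ii y}$ in $g\e^{\ii y}$. The derivative $\partial_{s_1}\partial_{s_2}^2\partial_{s_3}$ of that coefficient at $s=0$ is the coefficient of $\e^{-\ii y}$ in
\[
(\sin x\,\partial_y)(\sin y\,\partial_x)^2(\sin x\,\partial_y)\e^{\ii y},
\]
because the terms containing $\Delta$ do not reach this mode. It equals $1/8$. So for some small $s$ the two entries are positive and distinct, and the normalised powers of $P_0gP_0$ converge to an operator of rank one.

\subsection{Failure of the uniform bound for parallel shears}

Suppose that $X_i=(b_i(y),0)$ for all $i$. Then $\xi_1$ is preserved by $\mathcal G$, and Assumption~\ref{hyp:short} fails. For each $k\ge1$, the functions with horizontal frequency $\pm k$ form an invariant subspace on which $\Lambda\ge k^2$. They decay at rate at least $\kappa k^2$. Both parts of Theorem~\ref{th:main} are therefore false in this case, and Assumption~\ref{hyp:short} cannot simply be dropped.

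\end{document}
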